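\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\hfill$\Box$\bigskip}
\numberwithin{equation}{section}

\newcommand{\E}{\mathrm{E}}
\newcommand{\p}{\mathrm{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tPi}{\widetilde\Pi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Bayesian recovery of the initial condition\\ for the Navier--Stokes equations}
\author{Claude}
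\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the recovery of the initial velocity of a two-dimensional periodic viscous flow from noisy measurements at a single later time $T$, using a fixed Gaussian prior. This problem is both nonlinear and severely ill-posed. We prove that the posterior is approximately Gaussian, in Wasserstein distance for the $L^2$-norm and, under more smoothness, in total variation after a change of variables close to the identity. To first order its shape does not depend on the nonlinearity or the forcing. As consequences we obtain adaptive contraction at the minimax rate with the exact constant, and an explicit threshold at which the frequentist coverage of credible balls jumps from one to zero. The state at time $0<t\le T$ is recovered at the optimal rate $n^{-t/(2T)+o(1)}$. For $t>T$ a Bernstein--von Mises theorem holds, and credible bands for forecasts can have exact coverage while the credible ball for the initial condition has coverage zero. No smallness of the flow is assumed.
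\end{abstract}

\section{Introduction}

A viscous flow quickly forgets the fine structure of its initial state. If it is measured with noise at a time $T>0$, then only a few coordinates of that state can be learned from the data, and a Bayesian analysis fills in the others from the prior. One would like to know which coordinates are learned, how accurate the reconstruction is, and whether the spread of the posterior reflects this accuracy.

We answer these questions for the Navier--Stokes equations on the torus $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$, equipped with the uniform probability measure. Let $H$ be the space of square-integrable, divergence-free vector fields with mean zero, and $\mathbb P$ the orthogonal projection onto $H$. With $A=-\Delta$ and $B(v,w)=\mathbb P(v\cdot\nabla w)$, the velocity $u=u_\mu$ solves
\begin{equation}\label{NS}
u'+Au+B(u,u)=f_0,\qquad u(0)=\mu,
\end{equation}
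where $f_0\in H$ is a known, smooth force. (A viscosity $\nu\ne1$ is removed by a change of time, which multiplies $B$ and $f_0$ by $1/\nu$ and replaces $T$ by $\nu T$. The proofs are unaffected.) Write $G(\mu)=u_\mu(T)$. The data $Y$ follow one of the two models
\begin{gather}
Y=G(\mu)+\frac1{\sqrt n}Z,\label{WN}\\
Y=(X_j,Y_j)_{j\le n},\qquad Y_j=G(\mu)(X_j)+\epsilon_j.\label{Reg}
\end{gather}
Here $Z$ is white noise on $H$, the $X_j$ are uniform on $\mathbb T^2$, the $\epsilon_j$ are standard normal in $\mathbb R^2$, and all these variables are independent. The prior is
\begin{equation}\label{Prior}
\Pi=N(0,\Gamma),\qquad \Gamma=\tau^2A^{-1-\alpha},
\end{equation}
with fixed scale $\tau>0$. Its draws have every Sobolev regularity below $\alpha$.

For the heat equation this problem was analysed by \cite{KVZ13}, following the mildly ill-posed case in \cite{KVZ11}. They showed that oversmoothing priors attain the rate $(\log n)^{-\beta/2}$ for a $\beta$-regular truth but may give credible balls of coverage zero, whereas undersmoothing priors give coverage one. Extensions to other linear operators, priors and designs are in \cite{ASZ}, \cite{Ray} and \cite{GVY}. Exact minimax constants for linear problems of this type go back to \cite{GK}.

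Much less is known for \eqref{NS}. \cite{NT} proved posterior contraction at the rate $(\log n)^{-1/2}$ for the states at all times, together with a logarithmic lower bound for the initial state. Their prior is shrunk by a power of $n$, and the truth belongs to its reproducing kernel Hilbert space. \cite{Nickl} and \cite{KN} obtained Bernstein--von Mises theorems for reaction--diffusion and Navier--Stokes equations, again with shrunken priors. These require measurements arbitrarily close to time zero, which makes the problem mildly ill-posed. The coverage results for nonlinear problems of \cite{MNP}, \cite{BP} and \cite{KSV} also concern mildly ill-posed problems. They treat linear functionals, or use an explicit reduction to a linear problem.

We show that the picture found for the heat equation holds for \eqref{NS}, in a form that is sharp including constants. The decisive quantity is
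\begin{equation}\label{Cut}
\La=\La_n=\frac{\log n}{2T}.
\end{equation}
To first order, the posterior recovers the coordinates of $\mu$ whose eigenvalue for $A$ is below $\La$, and leaves the prior on the other coordinates unchanged. This is so however large the flow and the force are.

There are two obstacles. First, advection moves energy between frequencies, and the classical logarithmic convexity argument \citep{AN,BT} locates the cut-off only up to a factor that depends on the flow. We remove this factor by conjugating the advection term to one that nearly commutes with $A$. This is an averaging argument of the kind used by \cite{Sj} for damped waves, and we combine it with Carleman estimates and duality as in control theory \citep{FI}. Second, the posterior contracts so slowly that the usual bound on the error of linearizing $G$ is far larger than the noise level. We therefore linearize by a change of variables, in the spirit of the normal forms of \cite{FS}, and show that its Jacobian determinant is close to one.

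Sec.~2 contains the results on the initial condition and Sec.~3 those on later states. They are proved in Sec.~4, using lemmas that are collected in Sec.~5.

\subsection{Notation}

Let $(e_i)$ be an orthonormal basis of $H$ with $Ae_i=\lambda_ie_i$. The eigenvalues $1=\lambda_1\le\lambda_2\le\cdots$ are the numbers $|k|^2$ for $k\in\mathbb Z^2\setminus\{0\}$, so that $\#\{i:\lambda_i\le x\}\sim\pi x$. The Sobolev space $S^s$ has norm $\|\mu\|_s=\|A^{s/2}\mu\|$, where $\|\cdot\|$ is the norm of $H$ and also denotes the operator norm. We put $\|\mu\|_\HH=\|\Gamma^{-1/2}\mu\|$ on $\HH=S^{1+\alpha}$. The projection onto the span of $\{e_i:\lambda_i\le x\}$ is $P_x$, and $Q_x=I-P_x$. The class
\[
\Theta^\beta(R)=\{\mu:\|Q_x\mu\|\le Rx^{-\beta/2}\text{ for all }x>0\}
\]
contains the ball $\|\mu\|_\beta\le R$. By dyadic summation its elements satisfy $\|Q_x\mu\|_s\lesssim x^{(s-\beta)/2}$ for $0\le s<\beta$, and $\|P_x\mu\|_s\lesssim x^{(s-\beta)/2}$ for $s>\beta$.

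We write $\lesssim$ for inequality up to a constant, $\asymp$ if this holds both ways, and $\sim$ if the ratio tends to one. The Wasserstein distance of order $p$ is $\cW_p$. Expectations and the symbol $o_P$ refer to the true parameter $\mu_0$, and $u_0=u_{\mu_0}$.

\section{Recovering the full parameter}

Throughout the paper we assume that
\[
\alpha>3,\qquad 2<\beta\le\alpha,\qquad \mu_0\in\Theta^\beta(R).
\]
Smoother truths are included by taking $\beta=\alpha$. Constants and remainder terms are uniform over $\Theta^\beta(R)$. We denote the posterior by $\Pi_n=\Pi_n(\,\cdot\mid Y)$ and its mean by $\hat\mu$.

Let $B_bw=B(b,w)+B(w,b)$. For $h\in H$ let $v_h$ solve the linearized equation
\begin{equation}\label{Lin}
v'+Av+B_{u_0}v=0,\qquad v(0)=h,
\end{equation}
and put $Kh=v_h(T)$. In model \eqref{Reg} define $Z$ by $\ip Zg=n^{-1/2}\sum_j\epsilon_j\cdot g(X_j)$. In both models the variables $\ip Z{e_i}$ are then centered and uncorrelated with variance one. The posterior of the linearized problem is the Gaussian measure
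\begin{equation}\label{LinPost}
d\tPi_n(x)\propto e^{\tilde\ell(x)}d\Pi(x),\qquad
\tilde\ell(x)=\sqrt n\ip Z{K(x-\mu_0)}-\frac n2\|K(x-\mu_0)\|^2 .
\end{equation}
Our first theorem compares $\Pi_n$ with this measure. Let $\delta_n=\La^{-\min(\beta,\alpha-1)/2}$, and note that $\delta_n^3=o(\La^{-\beta})$ because $\alpha>3$.

\begin{theorem}\label{Gauss}
We have $\cW_2(\Pi_n,\tPi_n)=o_P(\La^{-\beta/2})$, relative to the norm of $H$.

If $\alpha>5$ and $\beta>2(\alpha+1)/3$, then there are nonrandom maps $\Phi_n:H\to H$, depending on $\mu_0$, such that $\sup_x\|\Phi_n(x)-x\|\lesssim\delta_n^2$ and
\[
\bigl\|\Pi_n-\tPi_n\circ\Phi_n^{-1}\bigr\|_{TV}=o_P(1).
\]
\end{theorem}

The operator $K$ depends on the unknown flow, and in general its singular vectors are not the $e_i$. The next theorem shows that this has no effect to first order.

\begin{theorem}\label{Shape}
For every $\eps\in(0,1)$,
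\begin{gather}
\cW_2\bigl(\Pi_n(\mu-\hat\mu\in\cdot\mid Y),\,N(0,Q_\La\Gamma)\bigr)=o_P(\La^{-\beta/2}),\label{Spread}\\
\|\hat\mu-P_\La\mu_0\|\le2\|(P_{(1+\eps)\La}-P_{(1-\eps)\La})\mu_0\|+o_P(\La^{-\beta/2}),\label{Centre}\\
\|Q_{(1+\eps)\La}\mu_0\|-o_P(\La^{-\beta/2})\le\|\hat\mu-\mu_0\|\le\|Q_{(1-\eps)\La}\mu_0\|+o_P(\La^{-\beta/2}).\label{Error}
\end{gather}
\end{theorem}

Thus a posterior draw looks like the true low frequencies plus the high frequencies of a prior draw. The dynamics enter this description only through \eqref{Cut}. It determines the radius of contraction exactly.

\begin{theorem}\label{Rate}
Let $2<\beta<\alpha$ and $\eps_n=R\,(2T/\log n)^{\beta/2}$.
\begin{itemize}
\item[(i)] For every $c>1$, uniformly in $\|\mu_0\|_\beta\le R$,
\[
\E_{\mu_0}\Pi_n(\mu:\|\mu-\mu_0\|>c\eps_n\mid Y)\to0,\qquad \p_{\mu_0}(\|\hat\mu-\mu_0\|>c\eps_n)\to0.
\]
\item[(ii)] For every $c<1$ and every sequence of estimators $\tilde\mu_n$,
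\[
\liminf_{n\to\infty}\sup_{\|\mu_0\|_\beta\le R}\p_{\mu_0}(\|\tilde\mu_n-\mu_0\|>c\eps_n)\ge1/2.
\]
\end{itemize}
\end{theorem}

A single Gaussian prior, independent of $n$, therefore attains the minimax constant simultaneously for all $R$ and all $\beta\in(2,\alpha)$.

We turn to the credible ball $\{\mu:\|\mu-\hat\mu\|\le r_{n,\gamma}\}$, where $\gamma\in(0,1)$ and $r_{n,\gamma}$ is the $(1-\gamma)$-quantile of $\|\mu-\hat\mu\|$ under the posterior. Its coverage is $\p_{\mu_0}(\|\hat\mu-\mu_0\|\le r_{n,\gamma})$. Define
\[
R_*=\tau\sqrt{\pi/\alpha},\qquad
\underline R=\liminf_{x\to\infty}x^{\alpha/2}\|Q_x\mu_0\|,\qquad
\overline R=\limsup_{x\to\infty}x^{\alpha/2}\|Q_x\mu_0\|.
\]

\begin{theorem}\label{Cover}
The radius satisfies $r_{n,\gamma}=R_*\La^{-\alpha/2}+o_P(\La^{-\beta/2})$. The coverage tends to
\begin{itemize}
\item[(i)] 1, if $\overline R<R_*$, and uniformly in $\|\mu_0\|_\alpha\le R$ if $R<R_*$;
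\item[(ii)] 0, if $R_*<\underline R\le\overline R<\infty$, and along some $\mu_0^n$ with $\|\mu_0^n\|_\alpha=R$ if $R>R_*$;
\item[(iii)] 0, if $\|Q_x\mu_0\|\asymp x^{-\beta/2}$ as $x\to\infty$ for some $\beta\in(2,\alpha)$.
\end{itemize}
\end{theorem}

Case (i) includes every fixed $\mu_0\in S^\alpha$. For matching regularities, Theorem~2.2 of \cite{KVZ13} distinguishes between sufficiently small and sufficiently large balls. Here the transition occurs at the explicit radius $R_*$, which depends neither on the flow nor on $T$ or $\gamma$.

\section{Recovering later states}

In data assimilation the posterior is also pushed forward to the state $u_\mu(t)$. Up to the time of observation the rate is polynomial, with an exponent proportional to $t$.

\begin{theorem}\label{Middle}
Let $0<t\le T$ and $\kappa>0$. Then
\[
\E_{\mu_0}\Pi_n\bigl(\mu:\|u_\mu(t)-u_0(t)\|>n^{-t/(2T)+\kappa}\mid Y\bigr)\to0.
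\]
Conversely, every sequence of estimators $\tilde u_n$ satisfies
\[
\liminf_{n\to\infty}\sup_{\|\mu_0\|_\beta\le R}\p_{\mu_0}\bigl(\|\tilde u_n-u_0(t)\|>n^{-t/(2T)-\kappa}\bigr)\ge1/2.
\]
\end{theorem}

For $t>T$ let $U$ be the solution operator of the differential equation in \eqref{Lin} from time $T$ to time $t$. For every $k\ge0$ it is a Hilbert--Schmidt operator from $H$ to $S^k$, so $N(0,UU^*)$ is a Gaussian measure on $S^k$. Let $\hat u$ be the posterior mean of $u_\mu(t)$.

\begin{theorem}\label{BvM}
Let $\alpha>5$ and $\beta>2(\alpha+1)/3$, and fix $\mu_0$, $t>T$ and $k\ge0$. Then, relative to the norm of $S^k$,
\[
\cW_1\Bigl(\Pi_n\bigl(\sqrt n(u_\mu(t)-\hat u)\in\cdot\mid Y\bigr),\,N(0,UU^*)\Bigr)=o_P(1),
\]
and $\sqrt n(\hat u-u_0(t))=UZ+o_P(1)$ converges in distribution to $N(0,UU^*)$. Consequently the $(1-\gamma)$-credible ball around $\hat u$ has asymptotic coverage $1-\gamma$, for every continuous seminorm on $S^k$ that does not vanish on the range of $U$.
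\end{theorem}

This includes simultaneous credible bands, for which the seminorm is the supremum norm. The theorem is compatible with Theorem~\ref{Cover}(iii), for instance if $\alpha=8$ and $\beta=7$. The same posterior then has coverage zero for the initial state and exact coverage for every future state.

Our proofs use periodicity, in Lemmas~\ref{Normal} and~\ref{Global}, and we make no claim for domains with boundary. We also do not claim that the lower bounds on $\alpha$ and $\beta$ are necessary.

\section{Proofs}

Let $\XX=C([0,T];H)\cap L^2(0,T;S^1)$ and $\YY=H^1(0,T;H)\cap L^2(0,T;S^2)$. Let $\mathcal D_M$ be the set of $b\in C([0,T];S^2)\cap C^1([0,T];H)$ with $\sup_t(\|b\|_2+\|b'\|)\le M$, and put $L_b=\partial_t+A+B_b$. We use the following standard facts; see \cite{CF}, \cite{Temam} and, for the polynomial bounds, \citet[Sec.~2.1]{KS}.
\begin{itemize}
\item[(F1)] We have $\|B(v,w)\|_{-1}^2\lesssim\|v\|\|v\|_1\|w\|\|w\|_1$ and $\|B_bw\|+\|B_b^*w\|\lesssim\|b\|_{3/2}\|w\|_1$. By duality $\|B_bw\|_{-1}\lesssim\|b\|_{3/2}\|w\|$. For $w\in S^2$, $\ip{B(w,w)}w=\ip{B(w,w)}{Aw}=0$.
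\item[(F2)] Equation \eqref{NS} has a unique solution in $\XX$ for each $\mu\in H$. Bounded sets of $\mu$ in $S^2$ give solutions in some $\mathcal D_M$. For every $k$ there is $p_k$ such that $\|u_\mu(t)\|_k\lesssim(1+\|\mu\|)^{p_k}$, locally uniformly in $t\in(0,\infty)$. By \eqref{NS} such bounds also hold for time derivatives.
\item[(F3)] For $b\in\mathcal D_M$ the problem $L_bz=f$, $z(0)=h$ is well posed in $\XX$ for $(f,h)\in L^2(0,T;S^{-1})\times H$, and in $\YY$ for $(f,h)\in L^2(0,T;H)\times S^1$. The same holds for the adjoint problem, backward in time. The operators $K:H\to S^k$ and $U:S^{-k}\to S^k$ are bounded for all $k$.
\end{itemize}
The difference $w=u_\mu-u_0$ satisfies
\begin{equation}\label{Diff}
L_{u_0}w=-B(w,w),\qquad L_{(u_\mu+u_0)/2}\,w=0.
\end{equation}
For $a\ge0$ define the norms
\[
\|w\|_{(a)}^2=\sup_{t\le T}e^{2a\La t}\|w(t)\|^2+\int_0^Te^{2a\La t}\|w\|_1^2\,dt,\qquad
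[f]_{(a)}^2=\int_0^Te^{2a\La t}\|f\|_{-1}^2\,dt.
\]
They increase with $a$. Since $e^{\La T}=\sqrt n$, we have $\|w(T)\|\le n^{-a/2}\|w\|_{(a)}$. By (F1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{Bil}
[B(v,w)]_{(a+c)}\lesssim\|v\|_{(a)}\|w\|_{(c)}.
\end{equation}
`Interpolation' refers to the inequality $\|g\|_s\le\|g\|^{1-s/k}\|g\|_k^{s/k}$, with $k$ large.

\subsection{Proof of Theorem~\ref{Gauss}}\label{ProofGauss}

Put $\zeta_n=\La^{1+\alpha}\delta_n^2$ and $\Delta_n=\zeta_n\delta_n$. Both are powers of $\La$, and $\zeta_n\ge\La^2$. Also $\La\delta_n\to0$.

With $g=G(\mu)-G(\mu_0)$, the log likelihood ratio of $\mu$ to $\mu_0$ is
\[
\ell(\mu)=\sqrt n\ip Zg-\frac n2\|g\|^2-\frac{\sqrt n}2\,\mathbb G_n(|g|^2).
\]
Here $\mathbb G_n=0$ in model \eqref{WN}, and $\mathbb G_n$ is the empirical process of the $X_j$ in model \eqref{Reg}. Both $Z$ and $\mathbb G_n$ have bounded second moments in the Sobolev norm of order $-2$. We work on the event, of probability tending to one, that these two norms are at most $\log n$. As the Sobolev space of order 2 is an algebra,
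\begin{equation}\label{Noise}
|\ip Zg|\le\|g\|_2\log n,\qquad |\mathbb G_n(|g|^2)|\lesssim\|g\|_2^2\log n,\qquad g\in S^2.
\end{equation}

\emph{Step 1: change of variables.} Let $\Omega$ and $\Phi$ be as in Lemma~\ref{Straight}, with $r=D\delta_n$ for an arbitrary constant $D$. For $x=\mu_0+h\in\Omega$ and $g=G(\Phi(x))-G(\mu_0)$ we have $\|Kh\|\le n^{-0.45}$ and $\|g-Kh\|\lesssim n^{-0.65}$. Both $g$ and $Kh$ are bounded in every $S^k$. Interpolation gives $\|g\|_2\lesssim n^{-0.4}$ and $\|g-Kh\|_2\lesssim n^{-0.6}$, and then \eqref{Noise} gives
\[
|\ell(\Phi(x))-\tilde\ell(x)|\lesssim n^{-0.1}\log n.
\]
The map $\Phi$ leaves $Q_{2\La}x$ unchanged. Moreover $\|P_{2\La}x\|_\HH\lesssim\zeta_n^{1/2}$ and $\|\Phi(x)-x\|_\HH\lesssim\zeta_n^{1/2}\delta_n$. Hence $\Phi$ changes the log prior density of $P_{2\La}x$ by $O(\Delta_n)$. Its log Jacobian determinant is $O(\La\delta_n)=O(\Delta_n)$. The finite-dimensional substitution rule, applied for fixed $Q_{2\La}x$, yields for all measurable $\varphi\ge0$
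\begin{equation}\label{Change}
\int_{\Phi(\Omega)}\varphi\,e^\ell\,d\Pi=\int_\Omega(\varphi\circ\Phi)\,e^{\tilde\ell+\chi}\,d\Pi,\qquad\text{where }\sup_\Omega|\chi|\lesssim\Delta_n.
\end{equation}

\emph{Step 2: the normalizing constant.} Take $\Xi$ from Lemma~\ref{Sep}(iii) with $(a,a')=(3/2,2)$. Let $\mathcal A$ be the set of $x$ such that
\[
\|Q_{2\La}x\|\le\delta_n,\qquad \|P_{2\La}(x-\mu_0)-\Xi Q_{2\La}(x-\mu_0)\|\le1/n.
\]
For $\mu_0+h\in\mathcal A$ that lemma gives $\|v_h\|_{(3/2)}\lesssim\delta_n+n^{-1/4}\lesssim\delta_n$. So $\mathcal A\subset\Omega$ for large $D$, and $\|Kh\|\lesssim n^{-3/4}$. By interpolation and \eqref{Noise}, $\tilde\ell\ge-1$ on $\mathcal A$ for large $n$.

The first condition defining $\mathcal A$ has prior probability tending to one. Given $Q_{2\La}x$, the second describes a ball of radius $1/n$ in dimension $O(\La)$, which has volume at least $e^{-C\La^2}$. On this ball $\|P_{2\La}x\|_\HH^2\lesssim\zeta_n$, so the prior density there is at least $e^{-C\zeta_n}$. By \eqref{Change} there is a constant $C_0$ with
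\begin{equation}\label{Denom}
\int e^\ell\,d\Pi\ge e^{-C_0\zeta_n}.
\end{equation}

\emph{Step 3: localization.} For $0<\kappa\le0.01$ let
\[
\mathcal G_\kappa=\{\mu:\|\mu-\mu_0\|\le C_1\delta_n,\ \|\mu\|_2\le C_1,\ \|G(\mu)-G(\mu_0)\|\le n^{-1/2+\kappa}\}.
\]
We claim that for a suitable $C_1$ and every $p\ge0$, with probability tending to one,
\begin{equation}\label{Local}
\int_{\mathcal G_\kappa^c}(1+\|\mu\|)^p\,d\Pi_n\le e^{-\La^2}.
\end{equation}
Choose $c>0$ so that $e^{Cc\La}\le n^{1/4}$ for the constant $C$ of Lemma~\ref{Global}, and let
\[
\mathcal F=\{\mu:\|\mu\|\le C_2\zeta_n^{1/2},\ \|Q_{c\La}\mu\|_2\le C_2\La\delta_n\}.
\]
As a Gaussian element of $S^2$, $Q_{c\La}\mu$ has second moment $O(\La^{2-\alpha})=o(\La^2\delta_n^2)$ and largest variance $O(\La^{1-\alpha})=O(\La^2\delta_n^2/\zeta_n)$. By Gaussian concentration, $\Pi(\mathcal F^c)\le e^{-(2C_0+6)\zeta_n}$ for large $C_2$. Since $\E e^{\ell(\mu)}=1$, the Cauchy--Schwarz and Markov inequalities show that $\int_{\mathcal F^c}(1+\|\mu\|)^pe^\ell d\Pi\le e^{-(C_0+2)\zeta_n}$ with probability tending to one.

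On $\mathcal F$ each Sobolev norm of $g=G(\mu)-G(\mu_0)$ is at most a power of $\log n$, by (F2). If in addition $\|g\|>n^{-1/2+\kappa}$, then $\|g\|_2\le n^{\kappa/2}\|g\|$ by interpolation, and \eqref{Noise} gives $\ell(\mu)\le-n\|g\|^2/4\le-n^{2\kappa}/4$. For the remaining $\mu\in\mathcal F$, Lemma~\ref{Global} with $x=c\La$ gives $\|\mu-\mu_0\|\lesssim\delta_n$. Then $\|\mu-\mu_0\|_2\le c\La\|\mu-\mu_0\|+\|Q_{c\La}(\mu-\mu_0)\|_2\lesssim\La\delta_n$, so $\mu\in\mathcal G_\kappa$. Together with \eqref{Denom} this proves \eqref{Local}.

For $\mu\in\mathcal G_\kappa$ we may apply Lemma~\ref{Sep}(i) to the second equation in \eqref{Diff}, with $(a,a')=(1-4\kappa,1-3\kappa)$. This gives
\begin{equation}\label{Decay}
\|u_\mu-u_0\|_{(1-4\kappa)}\lesssim\delta_n+n^{-\kappa/2}\lesssim\delta_n.
\end{equation}
By Lemma~\ref{Straight}(ii) it follows that $\mathcal G_{0.01}\subset\Phi(\Omega)$ if $D$ is large enough.

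\emph{Step 4: comparison.} By Lemma~\ref{Linear}, the set on which $\|x-\mu_0\|\le C\delta_n$ and $\|K(x-\mu_0)\|\le n^{-0.49}$ has $\tPi_n$-probability $1-o_P(1)$, for a suitable $C$. By Lemma~\ref{Sep}(i) with $(a,a')=(0.9,0.95)$, it is contained in $\Omega$ for large $D$. Fix $D$ so that this inclusion and that of Step~3 hold. Let $\Phi_n=\Phi$ on $\Omega$ and $\Phi_n(x)=x$ elsewhere.

Let $\nu_n$ be the law of $\Phi^{-1}(\mu)$ when $\mu$ follows $\Pi_n$ conditioned on $\Phi(\Omega)$. By \eqref{Change}, $d\nu_n/d\tPi_n$ is proportional to $1_\Omega e^\chi$, so that
\begin{equation}\label{Ratio}
\sup_\Omega\Bigl|\log\frac{d\nu_n}{d\tPi_n}\Bigr|\le C\Delta_n+o_P(1),\qquad\tPi_n(\Omega)=1-o_P(1).
\end{equation}
If $\alpha>5$ and $\beta>2(\alpha+1)/3$, then $\Delta_n\to0$. The assertion on total variation follows from \eqref{Ratio} and \eqref{Local}.

In general we use the inequality of \cite{Tal}: if $\tPi$ is Gaussian with covariance $\Sigma$, then $\cW_2^2(\nu,\tPi)\le2\|\Sigma\|\int\log(d\nu/d\tPi)\,d\nu$. With \eqref{Ratio} and Lemma~\ref{Linear}(i) it gives, with probability tending to one,
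\[
\cW_2^2(\nu_n,\tPi_n)\lesssim\La^{-1-\alpha}(\Delta_n+1)=\delta_n^3+\La^{-1-\alpha}=o(\La^{-\beta}).
\]
Finally $\cW_2(\nu_n,\nu_n\circ\Phi^{-1})\lesssim\delta_n^2$, and $\cW_2^2(\nu_n\circ\Phi^{-1},\Pi_n)\lesssim e^{-\La^2}$ by \eqref{Local}.

\subsection{Proof of Theorem~\ref{Shape}}

By Lemma~\ref{Linear}(i)--(ii) the three assertions hold for $\tPi_n$ and its mean. The distance between the means of two measures is at most their $\cW_2$-distance. The assertions therefore transfer to $\Pi_n$ by Theorem~\ref{Gauss}.

\subsection{Proof of Theorem~\ref{Rate}}\label{ProofRate}

The spread of $N(0,Q_\La\Gamma)$ is
\begin{equation}\label{sn}
s_n^2=\tau^2\sum_{\lambda_i>\La}\lambda_i^{-1-\alpha}\sim R_*^2\La^{-\alpha}.
\end{equation}
This is $o(\La^{-\beta})$, and $\|Q_{(1-\eps)\La}\mu_0\|\le(1-\eps)^{-\beta/2}\eps_n$. So (i) follows from \eqref{Spread} and \eqref{Error}.

For (ii) we linearize at the initial condition $0$. Fix $\eps\in(0,1/2)$ and $0<R'<R$. Let $\lambda_j\sim(1+\eps)\La$ be the first eigenvalue above $(1+\eps)\La$. Put $g=R'\lambda_j^{-\beta/2}e_j$ and $h=g+\Xi g$, with $\Xi$ from Lemma~\ref{Sep}(iii) for $(a,a')=(1+\eps/2,1+\eps)$. Then $\|v_h\|_{(0.9)}\lesssim\|g\|$ and $\|Kh\|=o(n^{-1/2})$.

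Apply Lemma~\ref{Straight} with $r$ a large multiple of $\|g\|$, and let $\mu^\pm=\Phi(\pm h)$. The vectors $\mu^\pm\mp g$ belong to $P_{2\La}H$ and have norm $o(\|g\|)$. Hence $\|\mu^\pm\|_\beta\to R'$ and
\[
\|\mu^+-\mu^-\|\sim2R'((1+\eps)\La)^{-\beta/2},\qquad\|G(\mu^+)-G(\mu^-)\|=o(n^{-1/2}).
\]
In both models the Kullback--Leibler divergence between the two laws of the data is $n\|G(\mu^+)-G(\mu^-)\|^2/2\to0$. For small $\eps$ and $R'$ close to $R$, the balls of radius $c\eps_n$ around $\mu^\pm$ are eventually disjoint. The two error probabilities of any estimator then add up to at least $1-o(1)$.

\subsection{Proof of Theorem~\ref{Cover}}

Under $N(0,Q_\La\Gamma)$ the square norm has mean $s_n^2$ and variance $O(\La^{-1-2\alpha})=o(s_n^4)$. With \eqref{Spread} and \eqref{sn} this gives the expansion of $r_{n,\gamma}$. Assertions (i) and (ii) follow on comparing it with \eqref{Error}, for $\beta=\alpha$ and small $\eps$. For the sequence in (ii) take $\mu_0^n=R\lambda_j^{-\alpha/2}e_j$, with $j$ as in Sec.~\ref{ProofRate}. In case (iii) the radius is $o_P(\La^{-\beta/2})$, while the lower bound in \eqref{Error} is of the order $\La^{-\beta/2}$.

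\subsection{Proof of Theorem~\ref{Middle}}

The upper bound follows from \eqref{Local} and \eqref{Decay}, since $e^{-\La t}=n^{-t/(2T)}$ and $\kappa$ in these displays is arbitrarily small.

For the lower bound let $w=u_{\mu^+}-u_{\mu^-}$, with $\mu^\pm$ from Sec.~\ref{ProofRate}. Then $\|P_{(1+2\eps)\La}w(0)\|\sim\|w(0)\|\asymp\La^{-\beta/2}$. Lemma~\ref{Sep}(i), applied on $[0,t]$ with $(a,a')=(1+2\eps,1+3\eps)$, gives $\|w(t)\|\gtrsim\La^{-\beta/2}n^{-(1+3\eps)t/(2T)}$. For small $\eps$ the same two-point argument applies.

\subsection{Proof of Theorem~\ref{BvM}}

We first show that for every $j\ge1$ there is $l$ such that, for each $\psi\in S^l$, some $h\in\HH$ satisfies
\begin{equation}\label{Approx}
\|Kh-\psi\|\lesssim\La^{-j}\|\psi\|_l,\qquad\|h\|_\HH\lesssim n^{1/4}\|\psi\|_l.
\end{equation}
Let $y(s)=\sum_{i=0}^j(s-T)^i\psi_i/i!$, where $\psi_0=\psi$ and $\psi_{i+1}=-\partial_s^i[(A+B_{u_0})y](T)$. The last expression involves only $\psi_0,\dots,\psi_i$. Since $u_0$ is smooth near time $T$, for large $l$ we have $\|\psi_i\|_\HH\lesssim\|\psi\|_l$ and $\|L_{u_0}y(s)\|\lesssim(T-s)^j\|\psi\|_l$ on $[0,T]$. Let $z=\cR L_{u_0}y$, with $\cR$ from Lemma~\ref{Sep}(ii) for $(a,a')=(0.2,0.4)$. Then $\|z(T)\|\lesssim\La^{-j}\|\psi\|_l$, and $z(0)\in P_\La H$ has norm $O(n^{0.2})\|\psi\|_l$. As $L_{u_0}(y-z)=0$, the vector $h=y(0)-z(0)$ satisfies \eqref{Approx}.

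Let $M_n$ be the operator of Lemma~\ref{Linear}(iii). By that lemma and \eqref{Approx},
\[
\|(I-M_n)^{1/2}\psi\|\le\|\psi-Kh\|+n^{-1/2}\|h\|_\HH\lesssim\La^{-j}\|\psi\|_l.
\]
By duality $(I-M_n)^{1/2}:H\to S^{-l}$ has norm $O(\La^{-j})$. The operator $U:S^{-l}\to S^k$ is Hilbert--Schmidt by (F3). Thus $U(I-M_n)^{1/2}:H\to S^k$ has Hilbert--Schmidt norm $O(\La^{-j})$ for every $j$.

Under $\tPi_n$ the variable $\xi(x)=\sqrt n\,UK(x-\mu_0)-UZ$ is Gaussian, with mean $-U(I-M_n)(Z+\sqrt nK\mu_0)$ and covariance $UM_nU^*$. By the preceding bound and Lemma~\ref{Linear}(iii) the mean is $o_P(1)$. Furthermore $U-UM_n^{1/2}=U(I-M_n)(I+M_n^{1/2})^{-1}$ tends to zero in Hilbert--Schmidt norm. So the law of $\xi$ under $\tPi_n$ tends to $N(0,UU^*)$ in $\cW_2$, in probability. By \eqref{Ratio}, in which $\Delta_n\to0$, and the Cauchy--Schwarz inequality, its law under $\nu_n$ has the same limit in $\cW_1$.

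Now let $x\in\Omega$ and $w=u_{\Phi(x)}-u_0$. Testing the first equation in \eqref{Diff} with $w$ bounds the norm of $w$ in $C([T,t];H)\cap L^2(T,t;S^1)$ by a multiple of $\|w(T)\|\lesssim n^{-0.45}$. Viewing $B(w,w)$ as a source term, we obtain $\|w(t)-Uw(T)\|\lesssim n^{-0.9}$ from (F1) and (F3). With Lemma~\ref{Straight}(i) and interpolation this gives
\[
\|w(t)-UK(x-\mu_0)\|_k\lesssim n^{-0.6}.
\]
The complement of $\Phi(\Omega)$ is negligible in $\cW_1$ by (F2) and \eqref{Local}, because $\sqrt n\,e^{-\La^2}\to0$. We conclude that the posterior law of $\sqrt n(u_\mu(t)-u_0(t))-UZ$ tends to $N(0,UU^*)$ in $\cW_1$, in probability. Taking means gives the expansion of $\hat u$, and recentering gives the first assertion.

In model \eqref{WN} the law of $UZ$ is $N(0,UU^*)$. In model \eqref{Reg} it converges to this law by the central limit theorem in Hilbert space. Under $N(0,UU^*)$ a seminorm as in the theorem has a continuous distribution function, strictly increasing on $(0,\infty)$. Hence $\sqrt n$ times the credible radius converges to its $(1-\gamma)$-quantile, and the coverage tends to $1-\gamma$.

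\section{Appendix}

In Lemmas~\ref{Normal}--\ref{Sep} the time $T>0$ is arbitrary and $\La$ is any sufficiently large number. Constants are uniform in $\La$ and in $b\in\mathcal D_M$. In the first two lemmas the spaces are complexified.

\begin{lemma}\label{Normal}
Let $b\in\mathcal D_M$, and let $\mathcal B$ be $B_b$ or $B_b^*$. For every $\eta>0$ there are invertible operators $\cE(t)$, skew-symmetric operators $V(t)$ and operators $W(t)$ such that, on $\YY$,
\[
\cE(\partial_t+A+\mathcal B)\cE^{-1}=\partial_t+A+V+W,
\]
and, for a constant $C=C(M,\eta)$,
\[
\|Vy\|\le C\|y\|_1,\qquad\|Wy\|^2+|\mathrm{Re}\ip{Ay}{Vy}|\le\eta\|y\|_1^2+C\|y\|^2.
\]
The operators $\cE^{\pm1}$ preserve $\YY$ and have norm at most $C$ on $H$ and $S^1$. For $0<a<a'$,
\begin{equation}\label{OffDiag}
\|P_{a\La}\cE^{\pm1}Q_{a'\La}\|\lesssim\La^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the orthonormal basis $\phi_k=\omega_k^\perp e^{ik\cdot x}$, where $\omega_k=k/|k|$ for $k\in\mathbb Z^2\setminus\{0\}$, and set $\omega_0=0$. Write $b=\sum_mb_me^{im\cdot x}$. Then $b_{-m}=\bar b_m$, $b_m\cdot m=0$ and $\sum_m|b_m|\le cM$ for a universal $c$.

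Fix $\delta>0$ and $m_0\ge1$, and let $b^\flat=P_{m_0^2}b$. For symbols with $a_m(-m)=0$ define $\Op(a)\phi_k=\sum_{|m|\le m_0}a_m(k)\phi_{k+m}$. We write $\equiv$ for equality up to an operator on $H$ whose norm is bounded in terms of $M,\delta,m_0$. Constants $C$ may depend on these three numbers.

We have $\mathbb P(b^\flat\cdot\nabla\phi_k)=\sum_{|m|\le m_0}i(b_m\cdot k)(\omega_k\cdot\omega_{k+m})\phi_{k+m}$ and $|\omega_{k+m}-\omega_k|\le2|m|/|k|$. Also $B(\cdot,b^\flat)\equiv0$. Hence $B_{b^\flat}\equiv D:=\Op(d)$, where $d_m(k)=ib_m\cdot k$. Advection is skew-symmetric, so $B_{b^\flat}^*\equiv-D$. The case $\mathcal B=B_b^*$ therefore follows by changing the sign of $b$ in the symbols, and we consider $\mathcal B=B_b$.

Let $X=\Op(x)$ and $V_0=\Op(v)$, where
\[
x_m(k)=\frac i2\,\frac{(b_m\cdot\omega_k)(m\cdot\omega_k)}{(m\cdot\omega_k)^2+\delta^2},\qquad
v_m(k)=\frac{i(b_m\cdot k)\,\delta^2}{(m\cdot\omega_k)^2+\delta^2}.
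\]
The operator $X$ is bounded on every $S^s$, and $\|X\|\le cM/\delta$ \emph{whatever the value of $m_0$}. Taking the commutator with $A$ multiplies a symbol by $2m\cdot k+|m|^2$. It follows that $[A,X]\equiv D-V_0$. For $a\in\{d,v\}$, the vector $[X,\Op(a)]\phi_k$ is the sum over $m,m'$ of
\[
\Bigl(\bigl(x_m(k+m')-x_m(k)\bigr)a_{m'}(k)-\bigl(a_{m'}(k+m)-a_{m'}(k)\bigr)x_m(k)\Bigr)\phi_{k+m+m'}.
\]
The first difference is $O(1/|k|)$, and $a_{m'}$ is Lipschitz with $a_{m'}(0)=0$. Thus $[X,D]\equiv[X,V_0]\equiv0$. Clearly also $[X,A^{1/2}]\equiv0$. Differentiation in $s$ shows that conjugation by $e^{sX}$, for $|s|\le1$, preserves each of $D$, $V_0$ and $A^{1/2}$ up to $\equiv$. With $\cE=e^X$ we obtain
\[
\cE A\cE^{-1}=A+\int_0^1e^{sX}[X,A]e^{-sX}ds\equiv A+V_0-D,\qquad\cE B_{b^\flat}\cE^{-1}\equiv D.
\]
The $b_m$ are continuously differentiable with $|b_m'|\le M$, so $\cE^{\pm1}$ preserve $\YY$ and $\cE(\cE^{-1})'\equiv0$.

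The symbol of $V_0^*$ is $-v_m(k+m)$, whence $V:=(V_0-V_0^*)/2\equiv V_0$. The asserted identity therefore holds with $W\equiv\cE B_{b-b^\flat}\cE^{-1}$. We have $\|b-b^\flat\|_{3/2}\le Mm_0^{-1/2}$ and $[A^{1/2},\cE^{\pm1}]\equiv0$. By (F1), for a universal $c'$,
\[
\|Wy\|\le c'Mm_0^{-1/2}e^{2cM/\delta}\|y\|_1+C\|y\|.
\]
Since $2|z|\delta^2/(z^2+\delta^2)\le\delta$ for real $z$, the symbol of $[A,V_0]$ is bounded by $\delta|b_m||k||k+m|+C|k|$. Consequently
\[
2|\mathrm{Re}\ip{Ay}{Vy}|=|\mathrm{Re}\ip{[A,V_0]y}y|\le cM\delta\|y\|_1^2+C\|y\|_1\|y\|.
\]
We choose first $\delta$ small and next $m_0$ large to obtain the bound with $\eta$.

Finally, $O=P_{a\La}\cE^{\pm1}Q_{a'\La}$ satisfies $OA^{1/2}\equiv A^{1/2}O$. Hence $\sqrt{a'\La}\,\|O\|\le\sqrt{a\La}\,\|O\|+C$, which is \eqref{OffDiag}.
\end{proof}

\begin{lemma}\label{Carleman}
Let $0<a_1<a_2$ and $\rho(t)=\La(a_1+(a_2-a_1)t/T)$. Apply Lemma~\ref{Normal} with $\eta=(a_2-a_1)/(8T(1+a_2))$, and let $\cL=\partial_t+A-\rho+V+W$. For $y\in\YY$ put
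\[
q_y(t)=\|y(t)\|_1^2-\rho(t)\|y(t)\|^2,\qquad
\mathcal I(y)=\int_0^T\bigl(\|y'+Vy\|^2+\|(A-\rho)y\|^2+\rho'\|y\|^2\bigr)dt.
\]
Then
\begin{gather}
\tfrac12\mathcal I(y)+q_y(T)-q_y(0)\le2\int_0^T\|\cL y\|^2dt,\label{C1}\\
\|y\|_1^2\le\La^{-1}\|(A-\rho)y\|^2+(1+a_2)\La\|y\|^2,\label{C2}\\
\sup_t\|y(t)\|^2\lesssim\La^{-1/2}\mathcal I(y),\qquad\|y(T-t)\|^2\le2\|y(T)\|^2+2t\,\mathcal I(y).\label{C3}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{C2} follows from $\|y\|_1^2=\ip{(A-\rho)y}y+\rho\|y\|^2$. As $V$ is skew-symmetric,
\[
\|\cL y-Wy\|^2=\|y'+Vy\|^2+\|(A-\rho)y\|^2+\rho'\|y\|^2+q_y'+2\,\mathrm{Re}\ip{Ay}{Vy}.
\]
So the sum of the first four terms on the right is at most $2\|\cL y\|^2+2\eta\|y\|_1^2+2C\|y\|^2$. By \eqref{C2} and the choice of $\eta$, for large $\La$,
\[
2\eta\|y\|_1^2+2C\|y\|^2\le\tfrac12\|(A-\rho)y\|^2+\tfrac12\rho'\|y\|^2.
\]
Integration gives \eqref{C1}. The bounds \eqref{C3} follow from $(\|y\|^2)'=2\,\mathrm{Re}\ip{y'+Vy}y$, the Cauchy--Schwarz inequality and $\rho'\asymp\La$.
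\end{proof}

The point of the next lemma is that $a'/a$ may be arbitrarily close to one, for any $M$.

\begin{lemma}\label{Sep}
Let $0<a<a'$ and $b\in\mathcal D_M$.
\begin{itemize}
\item[(i)] Every $w\in\XX$ with $L_bw=0$ satisfies
\[
\|w\|_{(a)}\lesssim\|w(0)\|+e^{a'\La T}\|w(T)\|,\qquad
\|P_{a\La}w(0)\|\lesssim\La^{-1/4}\|w(0)\|+e^{a'\La T}\|w(T)\|.
\]
\item[(ii)] There is a linear map $\cR:L^2(0,T;S^{-1})\to\XX$ with $L_b\cR f=f$, $(\cR f)(0)\in P_{a'\La}H$ and
\[
\|\cR f\|_{(a)}\lesssim[f]_{(a')},\qquad\|(\cR f)(T)\|^2\lesssim\La\int_0^Te^{-2a\La(T-t)}\|f\|_{-1}^2dt.
\]
\item[(iii)] There is a linear map $\Xi:Q_{a'\La}H\to P_{a'\La}H$ with $\|\Xi\|\lesssim\La^{-1/2}$ such that the solution of $L_bw=0$, $w(0)=g+\Xi g$ satisfies $\|w\|_{(a)}\lesssim\|g\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $a<a_0<a_1<a_2<a_3<a'$ and use the notation of Lemma~\ref{Carleman}. For any weight $\psi$ with $\psi(0)=0$ and $0\le\psi'\le a'\La$, testing $L_bz$ with $e^{2\psi}z$ gives
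\begin{equation}\label{Energy}
\sup_te^{2\psi}\|z\|^2+\int_0^Te^{2\psi}\|z\|_1^2\lesssim\|z(0)\|^2+\int_0^Te^{2\psi}\bigl(\La\|z\|^2+\|L_bz\|_{-1}^2\bigr).
\end{equation}

(i). By density we may assume $w\in\YY$. The function $y(t)=\exp(\int_0^t\rho)\,\cE w(t)$ satisfies $\cL y=0$. We remove its high initial frequencies by setting
\[
y_1(t)=e^{-t(A-a_1\La)}Q_{a_1\La+\sqrt\La}\,y(0),\qquad y_2=y-y_1.
\]
Then $\cL y_2=(\rho't-V-W)y_1$. Coordinatewise integration gives $\int(\La^2t^2\|y_1\|^2+\|y_1\|_1^2)dt\lesssim\sqrt\La\|y(0)\|^2$, so the same bound holds for $\int\|\cL y_2\|^2$. For the boundary terms we have
\begin{align*}
q_{y_2}(0)&\le\sqrt\La\|y(0)\|^2-(a_1-a_0)\La\|P_{a_0\La}y(0)\|^2,\\
-q_{y_2}(T)&\le a_2\La\|y_2(T)\|^2\lesssim\La\|y(T)\|^2+\|y(0)\|^2.
\end{align*}
Thus \eqref{C1} yields
\[
\mathcal I(y_2)+\La\|P_{a_0\La}y(0)\|^2\lesssim\sqrt\La\|y(0)\|^2+\La\|y(T)\|^2.
\]
With \eqref{OffDiag} this proves the second inequality. With \eqref{C3} it gives
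\[
\sup_te^{a_1\La t}\|w(t)\|\lesssim\|w(0)\|+\La^{1/4}e^{a_2\La T}\|w(T)\|.
\]
Inserting this in \eqref{Energy} with $\psi=a\La t$ proves the first inequality.

(ii). Let $\psi(t)=\int_{T-t}^T\rho$, so that $a_1\La\le\psi'\le a_2\La$. For $p\in\YY$ with $p(T)=0$ put $L_b^*p=-p'+Ap+B_b^*p$ and
\[
\mathcal N(p)^2=\|P_{a'\La}p(0)\|^2+\La^{-1}\int_0^Te^{-2\psi}\|L_b^*p\|^2dt.
\]
Apply the two preceding lemmas with $\mathcal B(s)=B_{b(T-s)}^*$ to the function defined by $y(T-t)=e^{-\psi(t)}\cE(T-t)p(t)$. Then $y(0)=0$ and $\int\|\cL y\|^2\lesssim\La\mathcal N(p)^2$. Furthermore
\[
q_y(T)\ge(a_3-a_2)\La\|y(T)\|^2-a_3\La\|P_{a_3\La}y(T)\|^2,
\]
and $\|P_{a_3\La}y(T)\|\lesssim\|P_{a'\La}p(0)\|+\La^{-1/2}\|y(T)\|$ by \eqref{OffDiag}. Hence \eqref{C1} gives
\[
\mathcal I(y)+\La\|y(T)\|^2\lesssim\La\mathcal N(p)^2.
\]
By \eqref{C3}, $\|y(T-t)\|^2\lesssim(1+\La t)\mathcal N(p)^2$. The integral $\La\int_0^Te^{-2(a'-a_2)\La t}(1+\La t)dt$ is bounded, so \eqref{C2} gives the first of the bounds
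\[
\int_0^Te^{-2a'\La t}\|p\|_1^2dt\lesssim\mathcal N(p)^2,\qquad\int_0^Te^{-2\psi}\|p\|_1^2dt\lesssim\La\mathcal N(p)^2.
\]
The second holds because $\int\|y\|_1^2\lesssim\mathcal I(y)$, again by \eqref{C2}.

These bounds control the norm of the functional $p\mapsto\int\ip fp$ relative to the Hilbert norm $\mathcal N$. By the Riesz theorem there are $z_0\in P_{a'\La}H$ and $z\in L^2(0,T;H)$, linear in $f$, such that $\int\ip fp=\int\ip z{L_b^*p}-\ip{z_0}{p(0)}$ for all $p$ as above, and
\[
\|z_0\|^2+\La\int_0^Te^{2\psi}\|z\|^2\lesssim\min\Bigl([f]_{(a')}^2,\ \La\int_0^Te^{2\psi}\|f\|_{-1}^2\Bigr).
\]
The solution in $\XX$ of $L_b\tilde z=f$, $\tilde z(0)=z_0$ satisfies the same identity. Since $L_b^*p$ ranges over all of $L^2(0,T;H)$, it equals $z$. We put $\cR f=z$. Both estimates follow from \eqref{Energy}.

(iii). Take $\cR$ for the pair $(a,a_3)$, and let $w=e^{-tA}g-\cR(B_be^{-tA}g)$ and $\Xi g=w(0)-g$. For $g\in Q_{a'\La}H$ we have $\|e^{-tA}g\|_{(a)}\lesssim\|g\|$, and $[B_be^{-tA}g]_{(a_3)}\lesssim\La^{-1/2}\|g\|$ by (F1). Now apply (ii).
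\end{proof}

The following estimate has a constant that does not depend on $\mu$, which is what allows a prior that is not shrunk with $n$. The cancellation behind it is well known; see \cite{CFKM}.

\begin{lemma}\label{Global}
There is a constant $C$, uniform over bounded sets of $\mu_0$ in $S^2$, such that for all $\mu\in S^2$ and $x\ge1$,
\[
\|\mu-\mu_0\|\le x^{-1}\|Q_x(\mu-\mu_0)\|_2+e^{Cx}\|G(\mu)-G(\mu_0)\|.
\]
\end{lemma}

\begin{proof}
Let $w=u_\mu-u_0$ with $w(0)\ne0$, and put $\theta=\|w\|_1^2/\|w\|^2\ge1$ as long as $w\ne0$. By (F1) the term $B(w,w)$ is orthogonal to $(A-\theta)w$. So \eqref{Diff} gives
\[
\tfrac12\theta'\|w\|^2=-\|(A-\theta)w\|^2-\ip{B_{u_0}w}{(A-\theta)w}\le\tfrac14\|B_{u_0}w\|^2\lesssim\theta\|w\|^2.
\]
Hence $\theta(t)\lesssim\theta(0)$. As $(\log\|w\|)'\ge-C\theta$, the function $w$ does not vanish and $\|w(0)\|\le e^{C\theta(0)}\|w(T)\|$. This settles the case $\theta(0)\le2x$. Otherwise $2x\|w(0)\|^2\le\|w(0)\|_1^2\le x\|w(0)\|^2+x^{-1}\|Q_xw(0)\|_2^2$, and the first term of the bound suffices.
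\end{proof}

From now on $\La$ is given by \eqref{Cut}.

\begin{lemma}\label{Straight}
Let $0<r=r_n\to0$ and $\Omega=\{\mu_0+h:\|v_h\|_{(0.9)}<r\}$. For large $n$ there is an injective $C^1$ map $\Phi:\Omega\to H$ with open range and the following properties, uniformly in $x\in\Omega$.
\begin{itemize}
\item[(i)] $\Phi(x)-x\in P_{2\La}H$, $\|\Phi(x)-x\|\lesssim r^2$, and $\|G(\Phi(x))-G(\mu_0)-K(x-\mu_0)\|\lesssim n^{-0.65}$.
\item[(ii)] $\Phi(\Omega)$ contains every $\mu$ with $\|u_\mu-u_0\|_{(0.9)}\le r/2$.
\item[(iii)] The restriction of the derivative $\Phi'(x)$ to $P_{2\La}H$ has determinant $e^{O(\La r)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cR$ and $\cR_1$ be the right inverses of $L_{u_0}$ from Lemma~\ref{Sep}(ii), for the pairs $(1.3,1.4)$ and $(0.8,0.9)$. By \eqref{Bil},
\begin{equation}\label{Quad}
\|\cR B(w,y)\|_{(1.3)}+\|\cR B(y,w)\|_{(1.3)}\lesssim\|w\|_{(0.9)}\|y\|_{(0.5)}.
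\end{equation}
For $x=\mu_0+h\in\Omega$, the contraction principle gives a unique solution of
\begin{equation}\label{Fix}
w=v_h-\cR B(w,w)
\end{equation}
in the ball $\|w\|_{(0.9)}\le2r$. It is $C^1$ in $h$ by the implicit function theorem. Define $\Phi(x)=\mu_0+w(0)$. Since $L_{u_0}w=-B(w,w)$, we have $u_{\Phi(x)}=u_0+w$. So (i) follows from $\|w-v_h\|_{(1.3)}\lesssim r^2$. The map is injective because $\Phi(x)$ determines $w$, and $w$ determines $v_h$.

For $\mu$ as in (ii), put $w=u_\mu-u_0$. Then $w+\cR B(w,w)$ is annihilated by $L_{u_0}$ and has $\|\cdot\|_{(0.9)}$-norm less than $r$. It therefore equals $v_h$ for some $\mu_0+h\in\Omega$. Thus $w$ solves \eqref{Fix}, and $\mu=\Phi(\mu_0+h)$.

For (iii) we do not bound $\Phi'(x)-I$ itself. Instead we write $\Phi'(x)$ as a quotient of two operators that are close to the identity in different norms. Let $w$ solve \eqref{Fix}, and put $\cT=\cR B_w$ and $\cT_1=\cR_1B_w$. By \eqref{Quad} and \eqref{Bil},
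\begin{equation}\label{TT}
\|\cT y\|_{(1.3)}\lesssim r\|y\|_{(0.5)},\qquad\|\cT_1y\|_{(0.8)}\lesssim r\|y\|_{(0)}.
\end{equation}
Hence $I+\cT$ and $I+\cT_1$ are invertible on $\XX$, with inverses bounded by 2 in the norms $\|\cdot\|_{(0.5)}$ and $\|\cdot\|_{(0)}$, respectively. Differentiating \eqref{Fix} gives $\Phi'(x)g=((I+\cT)^{-1}v_g)(0)$.

Decompose $g=g_1+g_2$ orthogonally, where $g_1$ is the projection on the spectral subspace $K^*K\ge n^{-0.6}$. Then $\|g_1\|\le n^{0.3}\|Kg\|$ and $\|Kg_2\|\le n^{-0.3}\|g_2\|$. By Lemma~\ref{Sep}(i) for the pair $(0.5,0.6)$ we have $\|v_{g_2}\|_{(0.5)}\lesssim\|g_2\|$. So the functions
\[
y_1=(I+\cT_1)^{-1}v_{g_1},\qquad y_2=(I+\cT)^{-1}v_{g_2}
\]
satisfy $\|y_1\|_{(0)}\lesssim\|g_1\|$ and $\|y_2\|_{(0.5)}\lesssim\|g_2\|$. Define linear maps into $P_{2\La}H$ by
\[
J_1g=-(\cT_1y_1+\cT y_2)(0),\qquad J_2g=(\cT y_1-\cT_1y_1)(0).
\]
Then $(y_1+y_2)(0)=g+J_1g$. The function $\cT y_1-\cT_1y_1$ is annihilated by $L_{u_0}$, and hence equals $v_{J_2g}$. It follows that $(I+\cT)(y_1+y_2)=v_{g+J_2g}$, so that
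\[
\Phi'(x)(I+J_2)=I+J_1.
\]
By \eqref{TT}, $\|J_1\|\lesssim r$. Since $\|y_1\|_{(0.5)}\le n^{0.25}\|y_1\|_{(0)}$, the same bounds give
\[
\|KJ_2g\|\le\|(\cT y_1)(T)\|+\|(\cT_1y_1)(T)\|\lesssim rn^{-0.4}\|g_1\|\le rn^{-0.1}\|Kg\|.
\]
The operator $K$ is injective, as is seen by letting $\La\to\infty$ in the second inequality of Lemma~\ref{Sep}(i). So $g\mapsto\|Kg\|$ is a norm, and all eigenvalues of both $J_1$ and $J_2$ on $P_{2\La}H$ are $O(r)$. This space has dimension $O(\La)$, which proves (iii). In particular $\Phi'(x)$ is invertible, and so $\Phi(\Omega)$ is open.
\end{proof}

It remains to analyse \eqref{LinPost}. Completing the square shows that $\tPi_n=N(m_n,\Sigma)$, where
\[
F=(I+n\Gamma^{1/2}K^*K\Gamma^{1/2})^{-1},\quad\Sigma=\Gamma^{1/2}F\Gamma^{1/2},\quad
m_n=\bar m+\sqrt n\,\Sigma K^*Z,\quad\bar m=n\Sigma K^*K\mu_0.
\]

\begin{lemma}\label{Linear}
\begin{itemize}
\item[(i)] $\|\Sigma\|\lesssim\La^{-1-\alpha}$, and $\cW_2^2(N(0,\Sigma),N(0,Q_\La\Gamma))+\E\|m_n-\bar m\|^2=o(\La^{-\alpha})$.
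\item[(ii)] The bounds \eqref{Centre} and \eqref{Error} hold for $\bar m$ in place of $\hat\mu$, with nonrandom remainders.
\item[(iii)] Let $M_n=nK\Sigma K^*=I-(I+nK\Gamma K^*)^{-1}$. Under $\tPi_n$ the variable $\sqrt nK(x-\mu_0)$ has mean $M_nZ-(I-M_n)\sqrt nK\mu_0$ and covariance $M_n$. For all $\kappa>0$ and $h\in\HH$,
\[
\tr M_n\lesssim n^\kappa,\quad\|(I-M_n)^{1/2}\sqrt nKh\|\le\|h\|_\HH,\quad\|(I-M_n)^{1/2}\sqrt nK\mu_0\|\lesssim\La^{(1+\alpha)/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1/2]$. Write $P_\pm,Q_\pm$ for the projections at $(1\pm\eps)\La$, and $\sigma_\pm^2=\tau^2((1\pm\eps)\La)^{-1-\alpha}$.

If $\|y\|=1$ and $h=\Gamma^{1/2}F^{1/2}y$, then $\|h\|_\HH^2+n\|Kh\|^2=1$. So $\|Q_-h\|\le\sigma_-$, and Lemma~\ref{Sep}(i) for the pair $(1-\eps,1-\eps/2)$ gives $\|P_-h\|\lesssim\La^{-1/4}\|h\|+n^{-\eps/4}$. Hence $\|P_-h\|=o(\sigma_-)$, and
\begin{equation}\label{Low}
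\|\Sigma\|\le(1+o(1))\sigma_-^2,\qquad\|\Sigma P_-\|=o(\sigma_-^2).
\end{equation}
Next take $\Xi$ for the pair $(1+\eps/2,1+\eps)$. For a unit vector $y\in Q_+H$ let $\tilde y=y+\Gamma^{-1/2}\Xi\Gamma^{1/2}y$. Then $\|\tilde y-y\|\le\|\Xi\|\to0$ and $\sqrt n\|K\Gamma^{1/2}\tilde y\|\lesssim n^{-\eps/4}$. The operator $I-F\ge0$ is bounded above by both $I$ and $n\Gamma^{1/2}K^*K\Gamma^{1/2}$. Therefore
\begin{equation}\label{High}
\|(I-F)^{1/2}Q_+\|\to0.
\end{equation}

(i). The first bound is in \eqref{Low}. In terms of the diagonal entries in the basis $(e_i)$, let
\[
d_n^2=\sum_{\lambda_i\le\La}\Gamma_{ii}F_{ii}+\sum_{\lambda_i>\La}\Gamma_{ii}(1-F_{ii}).
\]
The terms with $\lambda_i\le(1-\eps)\La$ contribute $o(\La^{-\alpha})$ by \eqref{Low}, and so do those with $\lambda_i>(1+\eps)\La$ by \eqref{High}. The others contribute at most $(C\eps+o(1))\La^{-\alpha}$. As $\eps$ is arbitrary, $d_n^2=o(\La^{-\alpha})$.

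Couple the two Gaussian measures by applying $\Gamma^{1/2}F^{1/2}$ and $\Gamma^{1/2}Q_\La$ to the same white noise. Because $(I-F^{1/2})^2\le I-F$, the mean square distance is at most $d_n^2$. The covariance of $m_n$ is $\Gamma^{1/2}(F-F^2)\Gamma^{1/2}$. Its trace is also at most $d_n^2$, since $F-F^2$ is bounded above by both $F$ and $I-F$.

(ii). Let $\mathsf S=n\Sigma K^*K$. Then $\|\mathsf Sh\|\le\|\Sigma\|^{1/2}\sqrt n\|Kh\|$ for all $h$. On finite linear combinations of the $e_i$ we have $\mathsf S=I-\Sigma\Gamma^{-1}=\Gamma^{1/2}(I-F)\Gamma^{-1/2}$. Split $\mu_0=g_-+g+g_+$, with $g_-=P_-\mu_0$ and $g_+=Q_+\mu_0$. By \eqref{Low}, \eqref{High} and Lemma~\ref{Sep}(iii),
\begin{align*}
\|(I-\mathsf S)g_-\|&\le\|\Sigma P_-\|\,\|\Gamma^{-1}g_-\|=o(\La^{-\beta/2}),\\
\|\mathsf Sg_+\|&\le\|\mathsf S(g_++\Xi g_+)\|+(1+\|\Sigma\|\sigma_+^{-2})\|\Xi g_+\|=o(\La^{-\beta/2}),\\
\|Q_+(I-\mathsf S)g\|&=\|\Gamma^{1/2}Q_+(I-F)\Gamma^{-1/2}g\|=o(\La^{-\beta/2}),\\
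\|(I-\mathsf S)g\|&\le(1+o(1))(\sigma_-/\sigma_+)^2\|g\|.
\end{align*}
Thus $\mu_0-\bar m=g_++e+o(\La^{-\beta/2})$, where $e\in P_+H$ and $\|e\|\le\|g\|+C\eps\La^{-\beta/2}$, with $C$ independent of $\eps$. Since $e\perp g_+$, this gives \eqref{Centre} and \eqref{Error} with an additional term $C\eps\La^{-\beta/2}$. The asserted bounds become stronger as $\eps$ decreases, so this term can be dropped.

(iii). The mean and covariance follow from those of $\tPi_n$. By (F3), $\ip{M_ne_i}{e_i}\le\min(1,n\|\Gamma^{1/2}K^*e_i\|^2)\lesssim\min(1,n\lambda_i^{-k})$. So $\tr M_n\lesssim n^{1/k}$ for every $k\ge2$. The second bound holds because $\|(I+OO^*)^{-1/2}O\|\le1$ for $O=\sqrt nK\Gamma^{1/2}$.

For the third, let $g=Q_{2\La}\mu_0$ and take $\Xi$ for the pair $(3/2,2)$. Then $\mu_0=(P_{2\La}\mu_0-\Xi g)+(g+\Xi g)$. The first term has $\HH$-norm $O(\La^{(1+\alpha)/2})$, and $\|K(g+\Xi g)\|\lesssim n^{-3/4}$.
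\end{proof}

\end{document}
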